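\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[Uniqueness of Lagrangian translators]{On the uniqueness of translating solutions to Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the translating solitons of Joyce, Lee and Tsui are the only non-minimal Lagrangian translators in $\C^n$, with finite entropy and bounded Lagrangian angle, that blow down to two planes meeting along a line. With a theorem of Lotay, Schulze and Sz\'ekelyhidi, this identifies all non-static exact almost calibrated ancient solutions in $\C^2$ of entropy less than three. The main tool is a two-point maximum principle for the symplectic form.
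\end{abstract}

\maketitle

\section{Introduction}

Let $\C^n$, $n\ge2$, carry its Euclidean metric, its complex structure $J$ and the symplectic form $\omega(\xi,\eta)=\im\sum\bar\xi_j\eta_j$. For an oriented Lagrangian immersion $X:L\to\C^n$, the Lagrangian angle $\theta$ is the argument of the complex determinant of an oriented tangent frame, and the mean curvature vector is $H=J\nabla\theta$. Consider the Lagrangian mean curvature flow
\begin{equation}\label{flow}
\Big(\frac{dX_t}{dt}\Big)^{\perp}=H.
\end{equation}
On a gradient graph it reduces to $v_t=\sum\arctan\lambda_i(D^2v)$. Its homothetic solutions are generated by
\begin{equation}\label{hom}
H=\alpha X^\perp,
\end{equation}
which describes self-shrinkers for $\alpha<0$, special Lagrangians for $\alpha=0$ and self-expanders for $\alpha>0$. Its translating solutions $L+tT$ are generated by the \emph{translators}
\begin{equation}\label{trans}
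H=T^\perp.
\end{equation}
After a unitary map and a dilation, we always take $T=(0,\dots,0,1)$.

Self-shrinkers with a real-valued angle are rigid. Entire graphical ones are planes by Chau-Chen-Yuan \cite{CCY}. The pseudo-Euclidean counterpart is due to Ding-Xin \cite{DX}, and the metrics in between were treated by Huang-Ou-Wang \cite{HOW}. More generally, Neves \cite{N} showed that tangent flows of solutions with bounded angle are unions of special Lagrangian cones. The smooth models for singularities must therefore be sought among the other ancient solutions, and the first case is that of solutions asymptotic to two planes.

For transverse planes the known examples are the necks of Lawlor \cite{La} and the expanders of Joyce-Lee-Tsui \cite{JLT}. For planes meeting along a line they are the translators of \cite{JLT}. Given $\alpha\ge0$ and $a=(a_1,\dots,a_m)\in(0,\infty)^m$, set
\begin{gather*}
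Q(y)=\frac1{y^2}\Big(e^{\alpha y^2}\prod_{j=1}^m(1+a_jy^2)-1\Big),\\
\phi_j(y)=\int_0^y\frac{dr}{(a_j^{-1}+r^2)\sqrt{Q(r)}},\qquad
\gamma_j(y)=\sqrt{a_j^{-1}+y^2}\;e^{i\phi_j(y)}.
\end{gather*}
With $m=n$, the Lawlor necks $(\alpha=0)$ and the expanders $(\alpha>0)$ are
$$\mathcal E_{\alpha,a}=\{(x_1\gamma_1(y),\dots,x_n\gamma_n(y))\,|\,x\in\mathbb S^{n-1},\ y\in\R\}.$$
With $m=n-1$ and $\alpha=1$, the translators are
$$\mathcal T_a=\Big\{\Big(x_1\gamma_1(y),\dots,x_m\gamma_m(y),\ \frac{y^2-|x|^2}2+i\int_0^y\frac{dr}{\sqrt{Q(r)}}\Big)\,\Big|\,x\in\R^m,\ y\in\R\Big\}.$$
All of them are properly embedded. They are the basic local models in Joyce's program \cite{J} for the Thomas-Yau conjecture.

Uniqueness of $\mathcal E_{\alpha,a}$ was proved by Lotay-Neves \cite{LN} for expanders in $\C^2$, and by Imagi-Joyce-Oliveira dos Santos \cite{IJO} for $n\ge3$ by means of Fukaya categories. For translators, Neves-Tian \cite{NT} gave conditions that force flatness. Lotay-Schulze-Sz\'ekelyhidi \cite{LSS} proved that an exact almost calibrated ancient solution which blows down to two planes with different angles, meeting along a line, is a translator. Their theorem does not say which translator it is. To our knowledge the uniqueness of $\mathcal T_a$ has remained open, even in $\C^2$.

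Here we prove it in all dimensions. Immersions are smooth and without boundary, and volume is counted with multiplicity. The \emph{entropy} of $L$ is
$$\sup_{x_0,\,r>0}\ (4\pi r^2)^{-n/2}\int_Le^{-|X-x_0|^2/4r^2}.$$
It is finite exactly when the area ratios of $L$ are bounded. A \emph{blow-down} of an ancient solution $L_t$ is a limit, as measures for $t<0$, of $R_i^{-1}L_{R_i^2t}$ with $R_i\to\infty$. For a translator we take $L_t=L+tT$. The angle of a translator is automatically real-valued; see Section 2.

\begin{theorem}\label{t1}
Let $L$ be a connected, properly immersed, non-minimal Lagrangian translator in $\C^n$ with finite entropy and bounded Lagrangian angle. Assume that one of its blow-downs is the union of two multiplicity one planes meeting along a line. Then, up to a translation and a unitary map fixing $T$, $L$ is one of the translators $\mathcal T_a$.
\end{theorem}

\begin{remark}
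We do not assume that $L$ is exact or embedded, and nothing is assumed about its topology, its curvature or the angles between the planes. Thus a pair of planes meeting along a line which is not the blow-down of a copy of some $\mathcal T_a$ is not the blow-down of any such $L$.
\end{remark}

A Lagrangian, or a solution of \eqref{flow}, is \emph{almost calibrated} if $\theta$ is real-valued and $\sup\theta-\inf\theta<\pi$.

\begin{theorem}\label{t2}
A connected, properly immersed, almost calibrated Lagrangian translator in $\C^2$ with entropy less than $3$ is a plane or is congruent to some $\mathcal T_a$.
\end{theorem}

\begin{theorem}\label{t3}
Let $L_t$, $t<0$, be an almost calibrated ancient solution of \eqref{flow} consisting of connected, properly immersed, exact Lagrangians with uniformly bounded entropy.

(i) If one blow-down is the union of two multiplicity one planes with different Lagrangian angles that meet along a line, then $L_t=\mathcal T_a+tT$ up to a rigid motion and a parabolic dilation.

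(ii) If $n=2$ and the entropy is bounded by a constant less than $3$, then either the same conclusion holds or $L_t$ is a static special Lagrangian.
\end{theorem}

We do not treat blow-downs whose planes share more than a line, such as the double plane of the grim reaper.

The method also applies to \eqref{hom}. We say that $L$ is \emph{asymptotic at rate $\rho$} to $P_1\cup P_2$ if, outside a compact set, it consists of two ends which are graphs of maps $Y_j:P_j\setminus B_R\to P_j^\perp$ with $|D^kY_j|=O(|x|^{\rho-1-k})$ for $k\le2$.

\begin{theorem}\label{t4}
Let $L$ be a connected, properly immersed Lagrangian solution of \eqref{hom} with real-valued angle, asymptotic at rate $\rho$ to two transverse Lagrangian subspaces. Assume that $\alpha>0$ and $\rho<2$, or that $\alpha=0$, $n\ge3$ and $\rho<0$. Then $L$ is a unitary image of some $\mathcal E_{\alpha,a}$.
\end{theorem}

\begin{remark}
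For exact embedded $L$, and for exact immersed $L$ with unobstructed Floer cohomology, this is the theorem of \cite{IJO}; see \cite{LN} for $n=2$. What is new is the removal of these hypotheses, and the elementary proof. When $\alpha=0$ and the planes are already assumed to be those of a Lawlor neck, uniqueness is known even among stationary integral cycles, by work of Li and Wang described in \cite{LW}.
\end{remark}

The idea of the proofs is that $\omega(X(p),X(q))$, or its reduction along $T$, obeys a maximum principle on the set of pairs with $\theta(p)=\theta(q)$. This forces each level set of $\theta$ into a Lagrangian plane, and the equation becomes an ODE. Two-point functions were used on level sets of harmonic functions by Rosay-Rudin \cite{RR}, for minimal tori by Brendle \cite{B}, and for minimal Lagrangian tori in $\mathbb{CP}^2$ by Luo-Ma-Yin \cite{LMY}. Our function is different from theirs.

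Section 2 contains the two-point principle, an estimate that excludes thin necks, and the solution of the ODE. We prove Theorem \ref{t1} in Section 3, Theorems \ref{t2} and \ref{t3} in Section 4, and Theorem \ref{t4} in Section 5.

\section{Lagrangian solitons in $\C^n$}

Write $X=(z,w)\in\C^{n-1}\times\C$, and let $\omega_0$ be the symplectic form of $\C^{n-1}$, pulled back to $\C^n$. Let $A$ denote the second fundamental form. For $n$-dimensional subspaces with orthogonal projections $\Pi_P,\Pi_{P'}$ we use the distance $\dd(P,P')=|\Pi_P-\Pi_{P'}|/\sqrt2$, with the Hilbert-Schmidt norm. Define
$$\cL=\Delta+\langle T,\nabla\,\cdot\,\rangle\ \text{ for \eqref{trans}},\qquad
\cL=\Delta+\alpha\langle X,\nabla\,\cdot\,\rangle\ \text{ for \eqref{hom}}.$$

On a translator $\nabla\theta=-(JT)^\top=-\nabla\im w$. So $\theta$ has a real-valued lift and $L$ is orientable. After a translation, we assume from now on that
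$$w=s-i\theta,\qquad s=\langle X,T\rangle.$$
We put $h=|H|=|T^\perp|=|\nabla\theta|$.

\begin{proposition}\label{p1}
On a Lagrangian translator,
\begin{equation}\label{id}
\cL z=0,\quad \cL\theta=0,\quad \cL s=1,\quad \Delta s=h^2=1-|\nabla s|^2,\quad \cL e^{-s}\le0 .
\end{equation}
The function
$$\Psi=\exp\Big(-\frac s2+\frac1{8n}\sqrt{1+|z|^2}\Big)$$
satisfies $\cL\Psi<0$. For any $n$-plane $P$, the function $\mathbf e=\dd(T_pL,P)^2$ satisfies $\cL\mathbf e\ge0$ wherever $\mathbf e\le\frac12$.
\end{proposition}

\begin{proof}
The formulas \eqref{id} follow from $\Delta X=T^\perp$ and $\cL X=T$. They give $\cL\log\Psi\le-\frac12+\frac18$, while $|\nabla\log\Psi|^2\le\frac14+\frac1{64}$. So $\cL\Psi<0$.

Let $\nu_k$ be an orthonormal basis of $P^\perp$, so that $\mathbf e=\sum|\nabla\langle X,\nu_k\rangle|^2$. The Bochner formula, the Gauss equation and $\nabla^2s=\langle A,H\rangle$ yield
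$$\tfrac12\cL\mathbf e=\sum_k|\langle A,\nu_k\rangle|^2-\sum_k|A(\nu_k^\top,\cdot)|^2\ge(1-2\mathbf e)|A|^2.\qedhere$$
\end{proof}

The next statement is the algebraic source of the maximum principle.

\begin{proposition}\label{p2}
Let $P,P'$ be Lagrangian subspaces with angles $\theta,\theta'\in\R$, and let $e_1\in P$, $e_1'\in P'$ be unit vectors.

(i) They can be completed to orthonormal bases of $P$ and $P'$ such that
\begin{equation}\label{alg}
\sum_{k=1}^n\omega(e_k,e_k')\ge-|\theta-\theta'|.
\end{equation}

(ii) If $\im w$ vanishes on $P\cap e_1^\perp$ and on $P'\cap e_1'^\perp$, the same holds with $\omega_0$ in place of $\omega$.
\end{proposition}

\begin{proof}
Write $(\xi,\eta)=\sum\bar\xi_j\eta_j$. Let $W$ be a complex square matrix of operator norm at most $1$, whose entrywise imaginary part is diagonal and nonnegative. The matrices $\re W+it\im W$, $0\le t\le1$, are convex combinations of $W$ and $\overline W$, so their minors have modulus at most $1$. Differentiating their determinant in $t$ gives
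\begin{equation}\label{det}
|\im\det W|\le\tr\im W .
\end{equation}

(i) By the singular value decomposition, choose $e_k,e_k'$ for $k\ge2$ so that the matrix $W=((e_k,e_l'))_{k,l\ge2}$ has diagonal nonnegative imaginary part. Its operator norm is at most $1$. The matrix $(e_1,\dots,e_n)$ is unitary with determinant $\pm e^{i\theta}$, so the conjugate of each entry is $\pm e^{-i\theta}$ times its cofactor. The same holds for the primed basis. The Cauchy-Binet formula then gives
$$(e_1,e_1')=\pm e^{i(\theta'-\theta)}\,\overline{\det W}.$$
By \eqref{det}, $|\omega(e_1,e_1')|\le|\theta-\theta'|+\sum_{k\ge2}\omega(e_k,e_k')$, which implies \eqref{alg}.

(ii) Since $w$ is real on $P\cap e_1^\perp$, it vanishes on an $(n-2)$-dimensional subspace of it, and likewise for $P'$. Choose orthonormal bases $e_k,e_k'$, $k\ge3$, of these subspaces so that $W=((e_k,e_l'))_{k,l\ge3}$ has diagonal nonnegative imaginary part. Complete them by $e_2,e_2'$, with signs such that $\omega_0(e_2,e_2')\ge0$.

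Expanding along the last row, we see that the cofactor of $z_j(e_1)$ is $(-1)^{j+n+1}w(e_2)$ times the minor of $(z(e_3),\dots,z(e_n))$ with the $j$-th row deleted. Hence
$$(z(e_1),z(e_1'))=\pm e^{i(\theta'-\theta)}\,w(e_2)\,w(e_2')\,\overline{\det W},$$
where $\det W=1$ if $n=2$. As $w(e_2),w(e_2')\in[-1,1]$, inequality \eqref{det} gives $|\omega_0(e_1,e_1')|\le|\theta-\theta'|+\sum_{k\ge3}\omega_0(e_k,e_k')$.
\end{proof}

\begin{proposition}\label{p3}
Consider one of the following situations:

(a) $L$ is a Lagrangian translator, $f=\theta$ and $\hat\omega=\omega_0$;

(b) $L$ is a Lagrangian solution of \eqref{hom}, $\cL f=0$, $\hat\omega=\omega$, and either $\theta=f$ or $\theta$ is constant.

\noindent Let $M=\{(p,q)\in L\times L\,|\,f(p)=f(q)\}$. Suppose that $u\in C^\infty(L\times L)$ and that $u|_M$ has a local maximum at $(p,q)$. Then there are $\lambda,\mu\ge0$ with $\lambda^2+\mu^2=1$, and orthonormal bases of $T_pL$ and $T_qL$ with $\sum\hat\omega(e_k,e_k')\ge0$, such that
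\begin{equation}\label{two}
\mathcal Du:=\lambda^2\cL_pu+\mu^2\cL_qu+2\lambda\mu\sum_{k=1}^n\nabla_p\nabla_qu\,(e_k,e_k')\le0\quad\text{at }(p,q).
\end{equation}
\end{proposition}

\begin{proof}
Subtracting a function that vanishes to fourth order, we may assume that the maximum is strict. Let $g(p,q)=f(p)-f(q)$. For large $N$ the function $u-Ng^2$ has a local maximum in $L\times L$ at a point $(p_N,q_N)$, and these points tend to $(p,q)$.

At $(p_N,q_N)$, choose unit vectors $e_1,e_1'$ with $\nabla f(p_N)=|\nabla f(p_N)|e_1$ and $\nabla f(q_N)=|\nabla f(q_N)|e_1'$. Choose $\lambda,\mu\ge0$ with $\lambda^2+\mu^2=1$ and $\lambda|\nabla f(p_N)|=\mu|\nabla f(q_N)|$. Complete the bases by Proposition \ref{p2}, and put $\xi_k=(\lambda e_k,\mu e_k')$.

The operator $\mathcal D$ is $\sum\nabla^2(\xi_k,\xi_k)$ plus first order terms, so $\mathcal D(u-Ng^2)\le0$. Since $\xi_kg=0$ and $\mathcal Dg=0$, we have $\mathcal D(g^2)=0$. Thus $\mathcal Du\le0$ at $(p_N,q_N)$. Now pass to a convergent subsequence of the weights and bases, and note that $\theta(p_N)-\theta(q_N)\to0$.
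\end{proof}

We next show that two sheets of a translator with different angles cannot be joined by a thin neck. In \cite{LSS} the sheets are separated with the help of exactness, following \cite{N}. We use Stokes' theorem on the level sets of $\theta$ and a De Giorgi iteration instead. We write $|E|$ for the volume of $E\subset L$.

\begin{proposition}\label{p4}
For $\delta\in(0,1)$ there is $\eps=\eps(n,\delta)>0$ with the following property. Let $L$ be a properly immersed Lagrangian translator, $R\ge1$ and $c,s_*\in\R$. For $1\le r\le2$ set
$$N_r=\{p\in L\,|\ |z|<2R,\ |s-s_*|<rR^2,\ |\theta-c|<r\delta\}.$$
If $|z|\le R$ on $N_2$ and $|N_2|\le\eps R^{n+1}$, then $N_1$ is empty.
\end{proposition}

\begin{proof}
Let $1\le r<r+d\le2$. Take cut-off functions $\eta(s)$ and $\beta(\theta)$ which equal $1$ on the intervals defining $N_r$ and are compactly supported in those defining $N_{r+d}$, with
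$$|\eta'|\le Cd^{-1}R^{-2},\qquad|\beta'|\le Cd^{-1},\qquad|\beta''|\le Cd^{-2}.$$
Here $C=C(n,\delta)$. By assumption $\eta\beta$ has compact support in $N_2$. All integrals below are taken within $N_2$.

\emph{Step 1.} Let $\Gamma$ be a regular level set of $\theta$ in $N_2$, and let $e_1=\nabla\theta/h,e_2,\dots,e_n$ be an oriented orthonormal frame along it. The cofactor identity for the entry $w(e_1)$, whose imaginary part is $-h$, reads
$$h=(-1)^{n+1}\im\big(e^{-i\theta}\,dz_1\wedge\dots\wedge dz_{n-1}(e_2,\dots,e_n)\big).$$
Apply Stokes' theorem on $\Gamma$ to $\eta^2z_1\,dz_2\wedge\dots\wedge dz_{n-1}$. On $\Gamma$ we have $ds=dw$, and the minors of a unitary matrix have modulus at most $1$. We obtain
$$\int_\Gamma\eta^2h\le2R\int_\Gamma\eta|\eta'|.$$
By the coarea formula, $\int\eta^2h^2\le2R\int\eta|\eta'|h$ over $\{|\theta-c|<r\delta\}$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{cacc}
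\int_{N_r}h^2\le Cd^{-2}R^{-2}|N_{r+d}|.
\end{equation}

\emph{Step 2.} Suppose $r+2d\le2$, and let $I$ be an interval of length $2R$. Choose $\zeta_0:\R\to[0,1]$ with $0\le\zeta_0'\le1/R$ and $\zeta_0'\ge1/(4R)$ on $I$. Put $\zeta=\zeta_0(s)\eta(s)$. By \eqref{id},
$$\operatorname{div}(\zeta\beta\nabla s+\zeta\beta'\nabla\theta)=\zeta'\beta(1-h^2)+\zeta(\beta+\beta'')h^2+\zeta'\beta'\langle\nabla s,\nabla\theta\rangle.$$
Integrating, we find
$$\int\zeta_0'\eta\beta\le\int|\eta'|\beta+Cd^{-2}\int_{N_{r+d}}\big(h^2+R^{-1}h\big).$$
Together with \eqref{cacc} this shows
\begin{equation}\label{slab}
|N_r\cap\{s\in I\}|\le Cd^{-4}R^{-1}|N_{r+2d}|.
\end{equation}

\emph{Step 3.} Suppose $r+3d\le2$, and put $v(r)=R^{-n-1}|N_r|$. Choose functions $\chi_k(s)$, $k\in\mathbb Z$, supported in $[(k-1)R,(k+1)R]$, with $\sum\chi_k^2=1$ and $|\chi_k'|\le C/R$. Let $g_k=\chi_k\eta\beta$. The Michael-Simon inequality \cite{MS} for $g_k^2$ and H\"older's inequality give
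$$\int g_k^2\le C|\spt g_k|^{2/n}\int\big(|\nabla g_k|^2+h^2g_k^2\big).$$
By \eqref{slab}, $|\spt g_k|\le Cd^{-4}R^nv(r+3d)$. By \eqref{cacc}, the sum over $k$ of the integrals on the right is at most $Cd^{-4}R^{-2}|N_{r+2d}|$. Hence
$$v(r)\le Cd^{-8}\,v(r+3d)^{1+2/n}.$$
So $v_k=v(1+2^{-k})$ satisfies $v_{k+1}\le C2^{8k}v_k^{1+2/n}$, and $v_k\to0$ if $v_0\le\eps$ is small enough. The open set $N_1$ then has zero volume, so it is empty.
\end{proof}

\begin{proposition}\label{p5}
Let $\alpha\ge0$. Let $U(t)\in U(m)$, real symmetric matrices $K(t)$ and $\chi(t)\in(0,\pi)$ solve
\begin{equation}\label{ode}
U'=-iUK,\qquad K'=-2\cot\chi\,K^2,\qquad\chi'=-\alpha-\tr K
\end{equation}
near $t_0$, with $K(t_0)>0$. Then there are $a\in(0,\infty)^m$, $U_0\in U(m)$, $O\in O(m)$ and a solution of $y'=-\sqrt{Q(y)}$ such that, near $t_0$,
$$U=U_0\diag(e^{i\phi_j(y)})\,O,\qquad K=O^{T}\diag(|\gamma_j(y)|^{-2})\,O,\qquad\cot\chi=yy'.$$
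\end{proposition}

\begin{proof}
These formulas define solutions of \eqref{ode}. The first two equations are immediate, and the third follows by differentiating
$$\sin^{-2}\chi=1+y^2Q=e^{\alpha y^2}\prod(1+a_jy^2).$$
It remains to match the data at $t_0$. Let $\kappa_j$ be the eigenvalues of $K(t_0)$. By the intermediate value theorem there is $y_0$ with $y_0^2<\min\kappa_j^{-1}$, $y_0\cot\chi(t_0)\le0$ and
$$e^{\alpha y_0^2}\prod(1-\kappa_jy_0^2)^{-1}=\sin^{-2}\chi(t_0).$$
Take $y(t_0)=y_0$ and $a_j^{-1}=\kappa_j^{-1}-y_0^2$. Then choose $O$ to match $K(t_0)$ and $U_0$ to match $U(t_0)$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

We first find the asymptotics of $L$ in the direction $T$, then apply the two-point principle, and finally integrate. Set $L^R_t=R^{-1}(L+R^2tT)$. We use three known results.

\smallskip
(H) \emph{Huisken's monotonicity formula} \cite{Hu}. Since $\theta$ solves the heat equation along \eqref{flow}, the integral of $F(\theta)$ against a backward heat kernel is nonincreasing in time for every convex $C^2$ function $F\ge0$.

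(N) \emph{Neves' structure theorem} \cite{N}, in its form for blow-downs \cite{LLS}; see also \cite{NT,LSS}. Suppose the area ratios and the angle are bounded. Then every sequence $R_i\to\infty$ has a subsequence for which there are numbers $\theta_1<\dots<\theta_N$ and nonzero integral special Lagrangian cones with these angles, with mass measures $\mu_j$, such that
\begin{equation}\label{neves}
\int_{L_t^{R_i}}F(\theta)\varphi\longrightarrow\sum_{j=1}^NF(\theta_j)\int\varphi\,d\mu_j
\end{equation}
for all $t<0$, $F\in C^2(\R)$ and $\varphi\in C_c^\infty(\C^n)$.

(W) \emph{White's regularity theorem} \cite{W}. Smooth proper mean curvature flows whose Gaussian density ratios, near a point and below a fixed scale, are less than $1+\eps(n)$ have uniformly bounded curvature and curvature derivatives near that point. In particular, if smooth proper flows with uniformly bounded area ratios converge as measures to a static multiplicity one plane in an open subset of space-time, they converge smoothly there.

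\begin{claim}\label{c1}
There are $\theta_1<\theta_2$ such that every limit in \eqref{neves} consists of two multiplicity one planes $V_1\times\R$, $V_2\times\R$ with angles $\theta_1,\theta_2$, where $V_j\subset\C^{n-1}$ is Lagrangian. Moreover $\theta_1<\theta<\theta_2$ on $L$.
\end{claim}

\begin{proof}
Let $\Theta_j\ge1$ be the density of $\mu_j$ at the origin. By (H), for convex $F\ge0$ the sum $\sum F(\theta_j)\Theta_j$ is independent of the sequence and bounds $F(\theta)$ from above on $L$. So $N$, $\theta_j$ and $\Theta_j$ are independent of the sequence, and
\begin{equation}\label{range}
\theta_1\le\theta\le\theta_N.
\end{equation}
By hypothesis $\sum\Theta_j=2$, and $N\ge2$ as $L$ is not minimal. Thus $N=2$ and both cones have density one, so they are planes. They are Lagrangian and lie in $\{\im w=0\}$, so they contain $T$. The strong maximum principle makes \eqref{range} strict.
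\end{proof}

Put
\begin{gather*}
c=\tfrac12(\theta_1+\theta_2),\qquad\Sigma_1=\{\theta<c\},\qquad\Sigma_2=\{\theta>c\},\\
\tau=\min\{\theta-\theta_1,\theta_2-\theta\},
\end{gather*}
and write $j(p)=j$ for $p\in\Sigma_j$. On $L^+=\{s\ge0\}$ the function $\varrho=(|z|^2+s)^{1/2}$ is proper.

\begin{claim}\label{c2}
Suppose that the planes $P_j=V_j\times\R$ obtained along $R_i$ satisfy $V_1\cap V_2=0$. If $p_i\in L^+$ and $\varrho(p_i)/R_i$ stays in a compact subset of $(0,\infty)$, then
\begin{equation}\label{reg}
\tau(p_i)\to0,\qquad|A|(p_i)\to0,\qquad\dd(T_{p_i}L,P_{j(p_i)})\to0 .
\end{equation}
Moreover, for each $t<0$, $R_i^{-1}(\Sigma_j+R_i^2tT)$ converges to $P_j$ smoothly and with multiplicity one near the origin.
\end{claim}

\begin{proof}
At the time $t_i=-s(p_i)/R_i^2$, the flow $L_t^{R_i}$ passes through the point $R_i^{-1}(z(p_i),-i\theta(p_i))$. We may assume that these points converge to $(z_0,0)$ and that $t_i\to t_0\le0$.

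Suppose first that $z_0\ne0$. Then $(z_0,0)$ lies on at most one of the planes. By \eqref{neves} at a time slightly before $t_0$, and by (H), the hypothesis of (W) holds near $((z_0,0),t_0)$. A subsequence of the flows converges smoothly there. By \eqref{neves} the limit is one plane $P_j$, with angle $\theta_j$, for $t<t_0$, and hence also for $t=t_0$. This proves \eqref{reg} in this case.

Now fix any $t_*<0$. Consider the sets of Proposition \ref{p4} with $s_*=-t_*R_i^2$, $R=\sqrt{s_*}/2$ and a fixed $\delta<\min\{1,(\theta_2-\theta_1)/4\}$. On $N_2$ the function $\tau$ is bounded away from zero, so the first case shows that $\ell=1+\sup_{N_2}|z|=o(R)$. Covering $N_2$ by $O(R^2/\ell)$ balls of radius $\ell$ gives $|N_2|=O(R^2\ell^{n-1})=o(R^{n+1})$. So $N_1$ is empty for large $i$.

Therefore, in a fixed space-time neighborhood of $(0,t_*)$, the sets $\Sigma_1$ and $\Sigma_2$ define two separate smooth proper flows. By \eqref{neves} and (W), they converge smoothly to $P_1$ and $P_2$, with angles $\theta_1$ and $\theta_2$. This proves the last assertion. It also proves \eqref{reg} when $z_0=0$, because then $t_0<0$.
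\end{proof}

From now on $P_j=V_j\times\R$ are the planes in the hypothesis of the theorem, obtained along $R_i$. Thus $V_1\cap V_2=0$.

\begin{claim}\label{c3}
Every blow-down consists of $P_1$ and $P_2$. Consequently \eqref{reg} holds for every divergent sequence in $L^+$.
\end{claim}

\begin{proof}
Fix a small $\delta>0$. Call $p\in L^+$ \emph{bad} if $\theta(p)=c$ or $\dd(T_pL,P_{j(p)})\ge\delta$. The bad points form a closed set. We note the following consequence of \eqref{neves} and (W), applied to the two separate flows near the space-time point $(0,-\frac14)$:

\smallskip
$(*)$ If $S_i\to\infty$ gives the blow-down $P_1',P_2'$, and there is no bad point with $S_i/4<\varrho<S_i$, then $\dd(P_j',P_j)\le\delta$.
\smallskip

\noindent So it suffices to prove that the bad set is bounded for every small $\delta$.

Suppose it is not. Let $S_i$ be the least value of $\varrho$ at a bad point with $\varrho\ge R_i$. By Claim \ref{c2}, $S_i/R_i\to\infty$. Let $P_1',P_2'$ be the blow-down along a subsequence of $S_i$. By $(*)$ these planes meet only along a line, so Claim \ref{c2} applies to $S_i$. Applied to a bad point with $\varrho=S_i$, it shows that $P_j'\ne P_j$ for some $j$.

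The set $D_i=\Sigma_j\cap\{s\ge R_i^2,\ \varrho\le S_i\}$ is compact for large $i$. On $D_i$ the function $\mathbf e=\dd(T_pL,P_j')^2$ is at most $4\delta^2\le\frac12$, and it is $o(1)$ where $\varrho=S_i$. Proposition \ref{p1} and the maximum principle give
$$\mathbf e\le o(1)+e^{R_i^2-s}\quad\text{on }D_i.$$
By Claim \ref{c2} for $R_i$, there are points of $D_i$ with $s=2R_i^2$ whose tangent planes tend to $P_j$. Hence $P_j=P_j'$, a contradiction.
\end{proof}

\begin{claim}\label{c4}
After a translation in $z$, the functions $d_j=\dist(z,V_j)$ satisfy
\begin{equation}\label{decay}
\tau\le C\min\{1,e^{-s}\}\ \text{ on }L,\qquad d_j\le C\sqrt{\tau\Psi}\ \text{ on }\Sigma_j\cup\{\theta=c\}.
\end{equation}
\end{claim}

\begin{proof}
By Claim \ref{c3} there is $s_0$ such that $\theta\ne c$ and $|A|\le1$ on $\{s\ge s_0\}$. On this set $\cL\tau=0$, and $\tau\to0$ at infinity. Comparison with $Ce^{-s}$ proves the first estimate. Interior gradient estimates then give $h=|\nabla\tau|\le Ce^{-s}\le\frac12$ on $\{s\ge s_0\}$, after increasing $s_0$.

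Follow the integral curve of $\nabla s/|\nabla s|^2$ from a point $p\in\Sigma_j\cap\{s\ge s_0\}$. Since $\nabla s=T-H$, we have $|dz/ds|\le2h$ along it. So the curve exists for all larger $s$, it stays in $\Sigma_j$, and $z$ has a limit $z_\infty(p)$ with
$$|z(p)-z_\infty(p)|\le Ce^{-s(p)}.$$
Two such curves in $\Sigma_j$ stay at bounded distance. By Claims \ref{c2} and \ref{c3}, at a large height they lie on a single graph over a ball in $P_j$, whose gradient tends to zero with the height. Hence all the limits $z_\infty(p)$ lie in one translate of $V_j$. The translates for $j=1,2$ meet in a point, which we move to the origin. Then
\begin{equation}\label{dj}
d_j\le Ce^{-s}\quad\text{on }\Sigma_j\cap\{s\ge s_0\}.
\end{equation}

On $\{\theta=c\}$ we have $s<s_0$, so $d_j\le|z|\le C_0\sqrt{\tau\Psi}$ there. Suppose that for some $\eps>0$ the function
$$G=d_j-C_0\sqrt{\tau\Psi}-\eps\Psi$$
takes a positive value $G_0$ in $\Sigma_j$. On $\Sigma_j\cap\{G\ge G_0\}$, $s$ is bounded above by \eqref{dj}, and $\eps\Psi\le|z|$. So this set is compact, and $G$ has a positive maximum in $\Sigma_j$. At that point $d_j$ is smooth and $\cL d_j\ge0$ by convexity. Also $\cL\sqrt{\tau\Psi}\le0$ by concavity, and $\cL\Psi<0$. Thus $\cL G>0$, a contradiction. Letting $\eps\to0$ proves \eqref{decay}.
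\end{proof}

\begin{claim}\label{c5}
If $\theta(p)=\theta(q)$, then $\sigma(p,q):=\omega_0(z(p),z(q))=0$.
\end{claim}

\begin{proof}
Let $M=\{\theta(p)=\theta(q)\}$, fix $\eps>0$, and put
$$u=\sigma-\eps\Psi(p)-\eps\Psi(q).$$
Since $V_j$ is Lagrangian, $|\sigma|\le|z(p)|d_j(q)+|z(q)|d_j(p)$. On $M$ we have $\tau(p)=\tau(q)$, so \eqref{decay} and Young's inequality give
$$u\le g(p)+g(q),\qquad g=C_\eps\tau|z|^2-\tfrac\eps2\Psi.$$
By \eqref{decay},
$$\tau|z|^2/\Psi\le Ce^{-|s|/2}|z|^2e^{-|z|/(8n)}.$$
So $g\le-\eps\Psi/4$ outside a compact set $\mathcal K\subset L$, and $g$ is bounded above.

Suppose $(p,q)\in M$ and $u(p,q)>0$. Then one of the points, say $p$, lies in $\mathcal K$. So $\tau(q)=\tau(p)$ is bounded away from zero, and $s(q)$ is bounded above. Also $g(q)\ge-\sup g$, so $\Psi(q)$ is bounded. Thus $q$ lies in a fixed compact set as well.

Consequently, if $u$ is positive somewhere on $M$, it attains a maximum on $M$. There Proposition \ref{p3} and $\cL z=0$ give
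$$0\ge\mathcal Du=2\lambda\mu\sum_k\omega_0(e_k,e_k')-\eps\lambda^2\cL\Psi(p)-\eps\mu^2\cL\Psi(q)>0,$$
which is impossible. Letting $\eps\to0$, we get $\sigma\le0$ on $M$. Since $\sigma$ is antisymmetric, it vanishes on $M$.
\end{proof}

We can now identify $L$. It is real analytic, so $\theta$ is not constant on any open set. Choose a regular value $\theta_0$ of $\theta$ attained at a point $p_0$ with $s(p_0)>0$. Let $\Gamma$ be the component of $\{\theta=\theta_0\}$ through $p_0$.

Where $h\ne0$, the vector $T$ is not tangent to $L$, so $z$ restricts to an immersion of the level sets of $\theta$. By Claim \ref{c5}, the real span of $z(\{\theta=t\})$ is isotropic. For $t$ near $\theta_0$ it contains the $(n-1)$-dimensional tangent space of the immersed level set near $p_0$, so it equals this space. It is therefore a Lagrangian subspace of $\C^{n-1}$ that depends smoothly on $t$. Write it as $U(t)\R^{n-1}$ with $U(t)$ unitary. Multiplying $U$ on the right by a path of orthogonal matrices, we arrange that $U'=-iUK$ with $K$ real symmetric.

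Near any point of $\Gamma$, the functions $x=U(\theta)^{-1}z\in\R^{n-1}$ and $\theta$ are coordinates, and
$$X=(U(\theta)x,\ s(x,\theta)-i\theta).$$
The Lagrangian condition $\omega(X_{x_k},X_\theta)=0$ says that $D_xs=-Kx$. So locally
\begin{equation}\label{quad}
s=S(\theta)-\tfrac12\,x\cdot K(\theta)x .
\end{equation}
Thus $X$ maps $\Gamma$ by a proper local diffeomorphism to the graph of one quadratic polynomial over $\R^{n-1}$, and hence onto it. The set $\Gamma\cap L^+$ is nonempty, and it is compact by Claim \ref{c3}. This forces $K(\theta_0)>0$.

The complex determinant of $(X_{x_1},\dots,X_{x_{n-1}},X_\theta)$ is
$$\det U\cdot\big(s_\theta-i(1+|Kx|^2)\big).$$
Let $-\chi\in(-\pi,0)$ be the argument of the second factor. Then $e^{i\theta}=\pm e^{-i\chi}\det U$. So near $p_0$, $\chi$ depends only on $\theta$, and $\chi'=-1-\tr K$. By \eqref{quad},
$$S'-\tfrac12\,x\cdot K'x=\cot\chi\,(1+x\cdot K^2x)$$
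for $x$ in an open set. Hence $S'=\cot\chi$ and $K'=-2\cot\chi\,K^2$.

We have obtained \eqref{ode} with $\alpha=1$. By Proposition \ref{p5}, $S=y^2/2$ and $-\theta=\int_0^yQ^{-1/2}$ up to constants. Writing $(Ox)_j=|\gamma_j(y)|\,\tilde x_j$, we see that a neighborhood of $p_0$ is mapped into $\mathcal T_a$, after a translation and a unitary map of $\C^{n-1}$. As $\mathcal T_a$ is a closed analytic submanifold and $L$ is connected, $X(L)\subset\mathcal T_a$. The proper local diffeomorphism $X:L\to\mathcal T_a\cong\R^n$ is then a diffeomorphism. \qed

\section{Proof of Theorems \ref{t2} and \ref{t3}}

\begin{proof}[Proof of Theorem \ref{t2}]
Apply (N). Each cone lies in $\{\im w=0\}$. The only Lagrangian subspace of this hyperplane with angle $\theta_j$ is $e^{i\theta_j}\R\times\R$, so $\mu_j$ is an integer multiple of this plane. The entropy bound shows that the total multiplicity is at most $2$.

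If $N=1$, then $\theta$ is constant by \eqref{range}, whose proof used only (H) and (N). Then $\im w$ is constant, all tangent planes of $L$ coincide, and $L$ is a plane. If $N=2$, both multiplicities are one and $0<\theta_2-\theta_1<\pi$. So the two planes meet exactly along $\R T$, and Theorem \ref{t1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We use the two main results of \cite{LSS}. They concern smooth, exact, almost calibrated ancient solutions with uniformly bounded area ratios. First, such a solution is a translator if one blow-down is a static union of two Lagrangian subspaces with distinct angles that meet along a line. Second, in $\C^2$ such a solution with entropy less than $3$ is special Lagrangian, a union of planes, or a translator.

In case (i), $L_t$ is therefore a translator. It is not minimal, because it is connected and its blow-down carries two different angles. After normalizing the velocity, we apply Theorem \ref{t1}. In case (ii), a connected solution that is not special Lagrangian is a non-minimal translator, and we apply Theorem \ref{t2}.
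\end{proof}

\section{Proof of Theorem \ref{t4}}

By scaling we may take $\alpha\in\{0,1\}$. We have $\cL X=\alpha X$ and $\nabla\theta=-\alpha(JX)^\top$, and the divergence of the last identity gives $\cL\theta=0$. Put $\sigma(p,q)=\omega(X(p),X(q))$. If $p$ and $q$ lie on the same end, then
\begin{equation}\label{ends}
|\sigma|\le C\big(|X(p)|\,|X(q)|^{\rho-1}+|X(q)|\,|X(p)|^{\rho-1}\big).
\end{equation}

In each case we shall choose a solution of $\cL f=0$ with different limits at the two ends. By the strong maximum principle, its values lie strictly between these limits. So its level sets are compact. Moreover, if $(p,q)$ diverges in $M=\{f(p)=f(q)\}$, then both points diverge and eventually lie on the same end. We show that $\sigma=0$ on $M$. By antisymmetry it suffices to exclude $\sup_M\sigma>0$.

\smallskip
\emph{Case 1: $\alpha=1$.} Take $f=\theta$, which has a limit at each end. If the limits were equal, $\theta$ would be constant and $X^\perp=0$. Then $L$ would be a smooth connected cone, that is, a plane, which has only one end. So the limits differ.

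The function $\psi=(n+2+|X|^2)^{1/2}$ satisfies $|\nabla\psi|\le1$ and $\cL\psi\le\psi-2/\psi$. By \eqref{ends}, $\sigma/(\psi(p)\psi(q))$ tends to zero at infinity in $M$. If it is positive somewhere, it has a maximum $\Lambda>0$. At a maximum point, Proposition \ref{p3} for $u=\sigma-\Lambda\psi(p)\psi(q)$ gives
$$0\ge\mathcal Du\ge2\Lambda\Big(\lambda^2\frac{\psi(q)}{\psi(p)}+\mu^2\frac{\psi(p)}{\psi(q)}-\lambda\mu\Big)>0,$$
a contradiction.

\smallskip
\emph{Case 2: $\alpha=0$.} Let $r=|X|$. Far out on each end, $r^{2-n}+r^{1-n}$ is subharmonic and $r^{2-n}-r^{1-n}$ is superharmonic. Solving Dirichlet problems on an exhaustion with these barriers, we get a harmonic function $f$ with limits $0$ and $1$. The same barriers show that $f$ on the first end, and $1-f$ on the second, are comparable to $r^{2-n}$. So $r(p)$ and $r(q)$ are comparable near infinity in $M$. By \eqref{ends} and $\rho<0$, $\sigma$ tends to zero at infinity in $M$.

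If $\sup_M\sigma>0$, the maximum points form a nonempty compact set. For small $\eps>0$ the function $u=\sigma+\eps r(p)^2+\eps r(q)^2$ then has a local maximum on $M$. There $\mathcal Du\ge2n\eps>0$, contradicting Proposition \ref{p3}.

\smallskip
Thus each level set of $f$ spans an isotropic subspace. Let $\Gamma_t$ be a smooth family of components of regular level sets $\{f=t\}$. A closed $(n-1)$-manifold does not immerse in $\R^{n-1}$, so the span of $\Gamma_t$ is Lagrangian, and it depends smoothly on $t$. As in Section 3, write it as $U(t)\R^n$ with $U'=-iUK$, and write $X=U(t)x$ on $\Gamma_t$. Along a vector field $\partial_t$ with $\partial_tf=1$,
$$\partial_tX=U(\dot x-iKx).$$
The Lagrangian condition says that $Kx$ is normal to the hypersurface $x(\Gamma_t)\subset\R^n$. So $x\cdot Kx$ is constant on $\Gamma_t$.

Since $L$ is analytic and is not a plane, we may assume that $K(t)\ne0$. At a point of $\Gamma_t$ where $|x|$ is largest, $Kx=\kappa x$ for some $\kappa\in\R$. Differentiate $x\cdot Kx$ twice along a geodesic $x(\cdot)$ of $\Gamma_t$ through this point, with unit tangent $\xi$. This gives $\xi\cdot K\xi=-\kappa\,x\cdot x''$, where $-x\cdot x''\ge1$. As $K\neq0$, it follows that $K$ is definite. Reparametrizing $t$, we may assume that $K>0$ and that $x(\Gamma_t)$ is the ellipsoid $x\cdot Kx=1$.

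Now $\theta'=-\alpha\,\omega(X,\partial_tX)=\alpha$, and $\dot x\cdot Kx=-\frac12x\cdot K'x$. The complex determinant of a tangent frame is a real multiple of
$$\det U\cdot\big(-\tfrac12\,x\cdot K'x-i|Kx|^2\big).$$
Since $\theta$ is constant on $\Gamma_t$, the argument $-\chi\in(-\pi,0)$ of the second factor depends only on $t$. Hence $K'=-2\cot\chi\,K^2$ and $\chi'=-\alpha-\tr K$. By Proposition \ref{p5}, an open part of $L$ lies in a unitary image of some $\mathcal E_{\alpha,a}$. By analyticity and properness, $L$ covers this submanifold. The covering has degree one because the two ends of $L$ are graphs over different planes. \qed

\end{document}
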